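\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Cech}{\check{\mathcal C}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\gl}{gldim}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
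\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Qu}[Thm]{Question}
\theoremstyle{remark}
\newtheorem{Bem}[Thm]{Remark}
\newtheorem{ex}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{defi}[Thm]{Definition}

\title[NCRs and rationality]{Noncommutative resolutions and rationality in arbitrary dimension and characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dao, Faber and Ingalls showed that a reduced Henselian surface singularity has a noncommutative resolution (NCR) exactly when its normalization is rational. We prove that an NCR forces rationality in every dimension and every characteristic: if a reduced excellent ring has an NCR, then the structure sheaf of any resolution of singularities has no higher cohomology. The result holds in a form that does not presuppose a resolution. In characteristic zero it extends to the centre of any module-finite algebra of finite global dimension. We also show that the Cohen--Macaulay property, which follows in characteristic zero and for crepant NCRs, can fail in each positive characteristic, and that rationality does not produce an NCR in any dimension above two.
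\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a commutative noetherian ring and let $M$ be a finitely generated module with full support. Following \cite{DITV,DFI}, one calls $A=\End_R(M)$ a \emph{noncommutative resolution} (NCR) of $R$ if $A$ has finite global dimension. It is \emph{crepant} (an NCCR) if in addition $M$ is torsion-free, $A$ is maximal Cohen--Macaulay over $R$, and $\gl A_\pp=\dim R_\pp$ for all primes $\pp$, see \cite{VdBnccr,DFI}.

Dao, Faber and Ingalls \cite[Thm.~3.5]{DFI} showed that a reduced two-dimensional Henselian local ring has an NCR if and only if its normalization $\widetilde R$ has rational singularities. In higher dimension they obtained rationality of $\widetilde R$ in codimension two. This leaves the following problem of Dao, Iyama, Takahashi and Vial, which we phrase so as to allow nonnormal rings.

\begin{Qu}[{\cite[Question 3.1]{DITV}}]\label{Qu:rational}
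If $R$ has an NCR, must $\widetilde R$ have rational singularities?
\end{Qu}

To our knowledge, there are two earlier positive answers in higher dimension, both in characteristic zero. Stafford and Van den Bergh \cite{SV} treated NCCRs of affine algebras, and Ingalls and Yasuda \cite{IY} sharpened their conclusion to log terminality. Without crepancy, \cite[Thm.~3.11]{DITV} treats normal standard graded rings that are already known to be Cohen--Macaulay, and rational away from the vertex. The question was raised in \cite[Question 5.2]{SV} for NCRs given by maximal Cohen--Macaulay modules. A closely related problem is:

\begin{Qu}[{cf.\ \cite[Question 1.3]{DFI}}]\label{Qu:centre}
Which singularities can occur in the centre of a ring of finite global dimension that is module-finite over that centre?
\end{Qu}

We answer Question \ref{Qu:rational} affirmatively. Since resolutions of singularities are not assumed to exist, we call $R$ \emph{birationally acyclic} if every higher cohomology class of the structure sheaf on a blow-up of a component of $\Spec R$ dies on a further blow-up (Def.~\ref{Def:acyclic}).

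\begin{Thm}\label{Thm:main}
A reduced noetherian ring $R$ with an NCR is birationally acyclic. If $R$ is also excellent, then:
\begin{enumerate}
\item $H^i(Y,\OO_Y)=0$ for all $i>0$ and every resolution $Y\to\Spec\widetilde R$;
\item $\widetilde R\to\RG(Y,\OO_Y)$ splits in $\mathbf D(\widetilde R)$ for every proper birational morphism $Y\to\Spec\widetilde R$ with $Y$ reduced;
\item if $\Q\subseteq R$, then $\widetilde R$ has rational singularities, and in particular is Cohen--Macaulay.
\end{enumerate}
\end{Thm}

The following results complement this theorem and show where it stops.
\begin{enumerate}
\item[(a)] In characteristic zero, (3) holds for nonreduced rings, and for the centres in Question \ref{Qu:centre} (Cor.~\ref{Cor:centre}).
\item[(b)] For an NCCR, $\widetilde R$ is Cohen--Macaulay and pseudo-rational in every characteristic, mixed characteristic included (Cor.~\ref{Cor:nccr}).
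\item[(c)] In dimension two, the equivalence of \cite{DFI} holds for all reduced excellent rings, local or not, with arbitrary residue fields (Cor.~\ref{Cor:surface}).
\item[(d)] In each positive characteristic there are normal rings with an NCR that are not Cohen--Macaulay (Thm.~\ref{Thm:nonCM}).
\item[(e)] In each dimension at least three there are complete rational singularities over $\mathbb C$ without an NCR (Example \ref{Ex:Enriques}).
\end{enumerate}

The obstructions in \cite{DITV,DFI} come from finite generation of Grothendieck groups. We use traces instead. A class $h\in H^i(Y,\OO_Y)$ acts on a perfect complex of $A$-modules, and the trace of this action vanishes for degree reasons. After a blow-up, the same trace can be computed a second time, and it equals $h$. Two ideas are borrowed. The trace of a perfect complex is the standard way to see that regular rings have property (2), see \cite{Bhatt,DLMV}. That correspondences supported over a proper closed subset should act trivially on $H^i(\OO)$ is the principle behind the work of Chatzistamatiou and R\"ulling \cite{CR11,CR15}.

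Section \ref{Sec:def} compares birational acyclicity with the usual notions of rationality. Section \ref{Sec:tools} contains the lemmas on traces and flattening that drive the argument. Theorem \ref{Thm:main} and (a)--(c) are proved in Section \ref{Sec:main}, and the examples (d) and (e) are constructed in Section \ref{Sec:examples}.

\subsection{Conventions and notation}
All commutative rings and schemes are noetherian. We write $\widetilde R$ for the normalization of $R_{\rm red}$, and $\mathbf D(-)$ for the derived category. A \emph{modification} of an integral scheme is a projective birational morphism from an integral scheme. A \emph{resolution} is a proper birational morphism from a regular scheme. Birational morphisms are bijective on generic points. Results of \cite{DFI} are numbered as in the arXiv version.

\section{Definitions of rationality and comparisons}\label{Sec:def}

A normal excellent $\Q$-algebra has \emph{rational singularities} if $H^i(Y,\OO_Y)=0$ for $i>0$ on a resolution $Y$. Resolutions exist by \cite{Temkin}, and such a ring is Cohen--Macaulay by Grauert--Riemenschneider vanishing (see \cite{Murayama} for this generality). The same definition is used for normal excellent surfaces, where projective resolutions exist by \cite{Lipman}.

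A normal excellent local ring $(B,\mm)$ of dimension $d$ is \emph{pseudo-rational} \cite{LT} if it is Cohen--Macaulay and $H^d_\mm(B)\to H^d_\mm(\RG(Y,\OO_Y))$ is injective for all proper birational $Y\to\Spec B$ with $Y$ normal. Rings with the splitting property in Theorem \ref{Thm:main}(2) are called \emph{birational derived splinters}, see \cite{Lyu}.

\begin{defi}\label{Def:acyclic}
A domain $B$ is \emph{birationally acyclic} if for every modification $Y$ of $\Spec B$ and every $h\in H^i(Y,\OO_Y)$ with $i>0$, there is a modification $\pi\colon T\to Y$ with $\pi^*h=0$. A ring $R$ is birationally acyclic if $R/\pp$ is so for every minimal prime $\pp$.
\end{defi}

Any two modifications are dominated by a third. So the property is unchanged by a finite birational extension of $B$, and an excellent ring $R$ has it if and only if $\widetilde R$ does. By Chow's lemma one may allow $Y$ to be any integral scheme that is proper and birational over $B$.

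\begin{Prop}\label{Prop:compare}
Let $B$ be a birationally acyclic normal domain, and let $Y\to\Spec B$ be proper and birational with $Y$ integral.
\begin{enumerate}
\item The map $B\to\RG(Y,\OO_Y)$ splits in $\mathbf D(B)$.
\item If $Y$ is regular, then $H^i(Y,\OO_Y)=0$ for $i>0$.
\end{enumerate}
In particular, if $B$ is excellent, local and Cohen--Macaulay, then it is pseudo-rational.
\end{Prop}

\begin{proof}
(1) The cohomology of $\OO_Y$ is finitely generated. So there is a tower $Y\leftarrow Y_1\leftarrow Y_2\leftarrow\cdots$ of modifications of $\Spec B$ in which each map is zero on $H^i(\OO)$ for all $i>0$. Since $B$ is normal, $H^0(Y_j,\OO)=B$. Hence the composite
\[
B\longrightarrow\RG(Y,\OO_Y)\longrightarrow\operatorname{hocolim}_j\RG(Y_j,\OO_{Y_j})
\]
is an isomorphism.

(2) View $h\in H^i(Y,\OO_Y)$ as a map $\OO_Y\to\OO_Y[i]$, and choose $\pi\colon T\to Y$ proper and birational with $\pi^*h=0$. As $Y$ is regular, $Q=\mathbf R\pi_*\OO_T$ is perfect of rank one. By the projection formula, $h\otimes 1_Q=\mathbf R\pi_*(\pi^*h)=0$. Its trace is $\rk(Q)\,h=h$, so $h=0$.

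The last assertion follows by applying $H^d_\mm$ to (1).
\end{proof}

\section{Traces and flattening}\label{Sec:tools}

Throughout this section $T$ is an integral scheme with an ample line bundle. We show that traces of complexes living on a Cartier divisor vanish. We then show that, after a modification, every coherent sheaf on $\PP^n_T$ is built from pieces that are flat over $T$ or over such a divisor.

\subsection{Traces}
Here a \emph{complex} is a bounded complex of quasi-coherent sheaves. It is \emph{strictly perfect} if its terms are vector bundles. On a scheme with an ample line bundle, any chain map from a strictly perfect complex to a perfect complex $Q$ factors through a quasi-isomorphism $E\to Q$ with $E$ strictly perfect \cite[Prop.~2.3.1]{TT}. Given such an $E$, one defines $\tr_Q\colon\sEnd(Q)\to\OO_T$ in $\mathbf D(T)$ as
\[
\sEnd(Q)\longrightarrow\sHom(E,Q)\xleftarrow{\ \sim\ }\sEnd(E)\longrightarrow\OO_T .
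\]
The Hom complexes are underived. The last map is the alternating sum of the traces in degree $0$, and is zero in the other degrees.

This is the restriction of the usual trace $\mathbf R\sEnd(Q)\to\OO_T$. Thus a chain map $h\colon Q\to Q[i]$ has a trace $\tr(h)\in H^i(T,\OO_T)$, which depends only on the pair $(Q,h)$ in $\mathbf D(T)$. Directly from the definition,
\begin{equation}\label{Equ:strict}
\tr(h)=0\quad\text{if $Q$ is strictly perfect and $h$ is a chain map of degree $i\neq0$.}
\end{equation}
The next lemma is due to Illusie \cite[V.3.7]{Illusie}. We recall the argument.

\begin{Lem}\label{Lem:additive}
Let $Q$ be a complex with a finite filtration whose successive quotients $Q_a$ are perfect. Let $\mc F\subseteq\sEnd(Q)$ be the subcomplex of maps that preserve the filtration. Then $\tr_Q|_{\mc F}$ is the sum of the composites $\mc F\to\sEnd(Q_a)\to\OO_T$.
\end{Lem}

\begin{proof}
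Using the factorization above and mapping cylinders, choose a filtered map $E\to Q$ such that the filtration of $E$ is termwise split, each quotient $E_a$ is strictly perfect, and each $E_a\to Q_a$ is a quasi-isomorphism. Denoting filtered maps by a subscript $F$, we obtain
\[
\mc F\longrightarrow\sHom_F(E,Q)\xleftarrow{\ \sim\ }\sEnd_F(E).
\]
This diagram maps to the diagrams that define $\tr_Q$ and $\tr_{Q_a}$. On $\sEnd_F(E)$ the claim says that the trace of a block triangular matrix is the sum of the traces of its diagonal blocks.
\end{proof}

\begin{Lem}\label{Lem:divisor}
Let $D\subset T$ be an effective Cartier divisor, and let $Q$ be a complex of $\OO_D$-modules that is perfect over $D$. Then $Q$ is perfect over $T$, and $\tr_Q\colon\sEnd(Q)\to\OO_T$ is zero.
\end{Lem}

\begin{proof}
Choose a quasi-isomorphism $E\to Q$ with $E$ strictly perfect over $D$. Each $E^j$ is perfect over $T$, hence so are $E$ and $Q$. Choose also a quasi-isomorphism $E'\to E$ with $E'$ strictly perfect over $T$. The three terms of
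\[
\sEnd(Q)\longrightarrow\sHom(E,Q)\xleftarrow{\ \sim\ }\sEnd(E)
\]
map compatibly to $\sHom(E',Q)$. So $\tr_Q$ factors through $\tr_E$, and it suffices to show that $\tr_E=0$.

Let $\mc F\subseteq\sEnd(E)$ be the subcomplex of terms of degree $\geq0$. The quotient $\sEnd(E)/\mc F$ lies in negative degrees, so it has no nonzero map to $\OO_T$ in $\mathbf D(T)$. It is therefore enough to show that $\tr_E|_{\mc F}=0$.

Now $\mc F$ preserves the filtration of $E$ by the subcomplexes $E^{\geq j}$. By Lemma \ref{Lem:additive}, $\tr_E|_{\mc F}$ is a sum of maps that factor through morphisms $\sEnd(E^j)\to\OO_T$. Each $\sEnd(E^j)$ is a torsion sheaf placed in degree $0$, so these morphisms vanish.
\end{proof}

\subsection{Flattening in layers}
What follows is a variant of flattening by blowing up \cite{RG}, in which torsion is kept rather than discarded. A sheaf on $\PP^n_T$ is said to be \emph{flat over a divisor} $D\subset T$ if it is annihilated by the ideal of $D$ and is flat over $\OO_D$.

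\begin{defi}
A coherent sheaf $F$ on $\PP^n_T$ is \emph{layered} if there are ideal sheaves $\OO_T=J_0\supseteq\dots\supseteq J_r=0$ such that each $J_{a-1}F/J_aF$ is flat over $T$ or over an effective Cartier divisor of $T$.
\end{defi}

\begin{Lem}\label{Lem:stable}
A layered sheaf $F$ has Tor-dimension at most one over $T$. For every modification $T'\to T$ one has $\mc Tor_1^{\OO_T}(F,\OO_{T'})=0$, and the pullback of $F$ is layered.
\end{Lem}

\begin{proof}
The preimage $D'\subset T'$ of an effective Cartier divisor $D$ is again one, so $\OO_D\otimes^{\mathbf L}_{\OO_T}\OO_{T'}=\OO_{D'}$. Hence the first two claims hold for each quotient of the filtration, and so for $F$. It also follows that the filtration pulls back to a filtration of the same kind.
\end{proof}

Order polynomials by their values at large integers. We use the flattening stratification \cite{Nitsure}. The fibres of a coherent sheaf $F$ on $\PP^n_T$ have finitely many Hilbert polynomials. If $P$ is the largest, there is a closed subscheme $T_P\subseteq T$ such that a morphism $T'\to T$ factors through $T_P$ exactly when the pullback of $F$ is flat over $T'$ with Hilbert polynomial $P$.

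\begin{Prop}\label{Prop:layered}
Every coherent sheaf $F$ on $\PP^n_T$ becomes layered after pullback along some modification of $T$.
\end{Prop}

\begin{proof}
Choose $m$ and $\rho$ such that every fibre of $F$ is a quotient of $\OO(-m)^{\rho}$. The set of Hilbert polynomials of such quotients, over all fields, is well-ordered. Indeed, by Gotzmann's representation \cite[\S4.3]{BH}, the Hilbert polynomial of a closed subscheme of $\PP^n$ has the form
\[
\sum_{j=1}^s\binom{l+a_j-j+1}{a_j},\qquad a_1\geq\dots\geq a_s\geq0 .
\]
These polynomials are ordered as the sequences $(a_j)$ are lexicographically, which is a well-ordering. Up to the shift by $m$, our polynomials are sums of $\rho$ of these, and a finite sum of well-ordered sets of polynomials is well-ordered. We may thus argue by induction on the largest Hilbert polynomial $P$ of a fibre of $F$.

Let $J$ be the ideal of $T_P$. If $J=0$, then $F$ is flat and we are done. Otherwise blow up $J$. The formation of $T_P$ commutes with base change, so we may assume that $J$ is invertible. Then $F/JF$ is flat over the Cartier divisor $T_P$, and $F_1=J^{-1}\otimes JF$ is a quotient of $F$.

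We claim that no fibre of $F_1$ has Hilbert polynomial $P$. Suppose that the fibre at $t$ does. Then $t\in T_P$. Pass to the local ring $(O,\mm)$ at $t$, write $J=(a)$, and put $G_l=\Gamma(\PP^n_O,F(l))$. For $l\gg0$, Serre vanishing gives the following:
\begin{itemize}
\item $G_l$ and $aG_l=\Gamma((aF)(l))$ are both minimally generated by $P(l)$ elements;
\item $G_l/aG_l$ is free of rank $P(l)$ over $O/(a)$;
\item $G_l/a\mm G_l=\Gamma((F/a\mm F)(l))$.
\end{itemize}
Write $G_l=O^{P(l)}/U$. The second fact gives $U=aU'$ for a submodule $U'\subseteq O^{P(l)}$. Then $aG_l\cong O^{P(l)}/U'$, so the first fact gives $U'\subseteq\mm O^{P(l)}$. Thus $G_l/a\mm G_l$ is free of rank $P(l)$ over $O/a\mm$ for all $l\gg0$. By the third fact, $F/a\mm F$ is flat over $O/a\mm$ with Hilbert polynomial $P$. The universal property of $T_P$ now gives $a\in a\mm$, contradicting Nakayama's lemma. This proves the claim.

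By induction $F_1$, and hence $JF$, becomes layered on some modification $T'$. By Lemma \ref{Lem:stable}, the sequence $0\to JF\to F\to F/JF\to0$ stays exact on $T'$. Therefore $F$ becomes layered on $T'$.
\end{proof}

\section{NC(C)Rs and rational singularities}\label{Sec:main}

We first prove a statement about arbitrary algebras of finite global dimension. Theorem \ref{Thm:main} is the case $\delta=1$.

\subsection{Algebras of finite global dimension}

\begin{Thm}\label{Thm:general}
Let $A$ be a module-finite $R$-algebra of finite global dimension. Let $\pp$ be a minimal prime of $R$ with residue field $K$, let $S$ be a simple left $A_\pp$-module, and put $\delta=\dim_K\End_{A_\pp}(S)$. Then every modification $Y$ of $\Spec R/\pp$ has a modification $\pi\colon T\to Y$ such that
\[
\delta\cdot\pi^*h=0\qquad\text{for all $h\in H^i(Y,\OO_Y)$ and all $i>0$.}
\]
\end{Thm}

\begin{proof}
Put $g=\gl A$.

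\smallskip
\emph{Step 1: a right module with Euler characteristic $\delta$.}
The ring $A_\pp$ is artinian, and $\pp S=0$. For a finitely generated right $A_\pp$-module $N$, set
\[
\chi(N)=\sum_{q=0}^g(-1)^q\dim_K\Tor^{A_\pp}_q(N,S).
\]
This is additive on short exact sequences. Let $e$ be an idempotent such that $A_\pp e$ is the projective cover of $S$. Then $\chi(eA_\pp)=\dim_KeS=\delta$. So $N=\bigoplus_j\pp^jeA_\pp/\pp^{j+1}eA_\pp$ satisfies $\pp N=0$ and $\chi(N)=\delta$. Choose finitely generated $A$-submodules $L\subseteq N$ and $L'\subseteq S$ with $L_\pp=N$ and $L'_\pp=S$. Both are annihilated by $\pp$.

\smallskip
\emph{Step 2: the choice of $T$.}
Embed $Y$ in $\PP^n_R$, and let $U_0,\dots,U_n$ be the standard affine cover of $Y$. Let $\mc L$ be the pullback of $L$ to $Y$. It is a coherent sheaf with a right action of $A$.

Choose $R$-module generators of $L'$. They present $S$ as a quotient of some $K^r$, that is, as a $K$-point of a Grassmannian. Let $T$ be the closure of this point in the product of $Y$ with the Grassmannian. Then $\pi\colon T\to Y$ is a modification, and the pullback of $L'$ to $T$ modulo torsion is a vector bundle $\mc V$. It carries an $\OO_T$-linear left action of $A$ and has generic fibre $S$. Whenever we replace $T$ by a further modification, we replace $\mc V$ by its pullback.

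Let $W=Y\times_RT\subseteq\PP^n_T$. Define quasi-coherent sheaves $\mc H_q$ on $W$ by
\[
\mc H_q(U\times T_0)=\Tor^A_q\big(\mc L(U),\mc V(T_0)\big)
\]
for affine open sets $U\subseteq Y$ and $T_0\subseteq T$. They vanish for $q>g$. We show that $T$ can be chosen so that all $\mc H_q$ are coherent and layered.

The sheaf $\mc L$ comes from a finitely generated graded right module over $A[x_0,\dots,x_n]$. Resolve this module by finitely generated graded free modules, tensor over $A$ with $\mc V$, and sheafify. The result is a complex $\mc K_\bullet$ of vector bundles on $\PP^n_T$, whose formation commutes with modifications of $T$. On the chart $x_j\neq0$ the resolution becomes an $A$-free resolution of $\mc L(U_j)$. So the homology sheaves of $\mc K_\bullet$ are the $\mc H_q$, which are therefore coherent.

Let $\mc B_q$ and $\mc C_q$ be the image and the cokernel of $\mc K_{q+1}\to\mc K_q$, and put $\mc B_{-1}=0$. Cokernels commute with pullback. So by Prop.~\ref{Prop:layered} and Lemma \ref{Lem:stable} we may assume that $\mc C_0,\dots,\mc C_g$ are layered. Consider, for $0\le q\leq g$, the exact sequences
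\[
0\to\mc B_q\to\mc K_q\to\mc C_q\to0,\qquad 0\to\mc H_q\to\mc C_q\to\mc B_{q-1}\to0 .
\]
By Lemma \ref{Lem:stable}, $\mc B_q$ is flat over $T$, and both sequences stay exact under further modifications. Hence the formation of $\mc H_q$ now commutes with such modifications. A second application of Prop.~\ref{Prop:layered} makes all $\mc H_q$ layered. Fix this $T$.

\smallskip
\emph{Step 3: the trace on $\mc H_q$.}
Represent $h$ by a \v Cech cocycle for the cover $(U_j)$. For a coherent sheaf $F$ on $W$, let $\Cech(F)$ be the pushforward to $T$ of its \v Cech complex for the cover $(U_j\times T)$. This is a bounded complex of quasi-coherent sheaves with coherent cohomology, and $F\mapsto\Cech(F)$ is exact. Cup product with $h$ is a chain map $\Cech(F)\to\Cech(F)[i]$, natural in $F$. When $\Cech(F)$ is perfect, we denote the trace of this map by $t(F)\in H^i(T,\OO_T)$. We consider two cases.

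Suppose that $F$ is flat over an effective Cartier divisor $D\subset T$. Then $\Cech(F)$ consists of flat $\OO_D$-modules, so it is perfect over $D$. By Lemma \ref{Lem:divisor}, $t(F)=0$.

Suppose that $F$ is flat over $T$. Let $\Gamma\subseteq W$ be the graph of $\pi$. The schemes $\Gamma$ and $W$ have the same fibre over the generic point of $T$, namely $\Spec K$. As $F$ has no $\OO_T$-torsion, it is annihilated by the ideal of $\Gamma$. So $F$ is a vector bundle on $\Gamma\cong T$, and $\Cech(F)$ is its \v Cech resolution for the cover $(\pi^{-1}U_j)$. The cup product represents $\pi^*h\otimes1_F$. Hence $t(F)=\rk(F)\,\pi^*h$.

Each $\mc H_q$ has a filtration by $\OO_W$-submodules with quotients of these two types, and its generic fibre is $\Tor_q^{A_\pp}(N,S)$. So $\Cech(\mc H_q)$ is perfect, and Lemma \ref{Lem:additive} gives
\begin{equation}\label{Equ:first}
\sum_q(-1)^q\,t(\mc H_q)=\chi(N)\,\pi^*h=\delta\,\pi^*h .
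\end{equation}

\smallskip
\emph{Step 4: the alternating sum vanishes.}
Let $C^\bullet$ be the \v Cech complex of sections of $\mc L$ for the cover $(U_j)$. It is a bounded complex of right $A$-modules, with finitely generated cohomology because $Y$ is projective over $R$. Cup product with $h$ is an $A$-linear chain map $C^\bullet\to C^\bullet[i]$.

Choose a projective Cartan--Eilenberg resolution $P^\bullet_\bullet\to C^\bullet$ over $A$, with $P^p_q=0$ unless $0\leq p\leq n$ and $0\leq q\leq g$. The cup product lifts to a map of double complexes $\tilde h\colon P^p_q\to P^{p+i}_q$, see \cite[XVII.1]{CE}. Let
\[
Q=\Tot(P^\bullet_\bullet)\otimes_A\mc V .
\]
This is a bounded complex of quasi-coherent sheaves on $T$, on which $\tilde h$ acts with degree $i$. We compute its trace in two ways.

The $p$-th column $P^p_\bullet\otimes_A\mc V$ has homology $\Tor_q^A(C^p,\mc V)=\Cech^p(\mc H_q)$. Filter $Q$ by the canonical truncations of the columns. This filtration is finite and is preserved by $\tilde h$. Its $q$-th quotient maps quasi-isomorphically to $\Cech(\mc H_q)\otimes\Z[q]$, and under this map $\tilde h$ corresponds to $(h\cup-)\otimes1$. By Lemma \ref{Lem:additive},
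\[
\tr(\tilde h)=\sum_q(-1)^q\,t(\mc H_q).
\]

On the other hand, $\Tot(P^\bullet_\bullet)$ is a bounded complex of projective $A$-modules with finitely generated cohomology. It is therefore homotopy equivalent to a bounded complex $P'$ of finitely generated projective $A$-modules, and $\tilde h$ corresponds to a chain map $h'\colon P'\to P'[i]$. Thus $(Q,\tilde h)$ is isomorphic in $\mathbf D(T)$ to $(P'\otimes_A\mc V,\,h'\otimes1)$. The complex $P'\otimes_A\mc V$ is strictly perfect and $i\neq0$, so $\tr(\tilde h)=0$ by \eqref{Equ:strict}. Together with \eqref{Equ:first} this gives $\delta\,\pi^*h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Let $M$ give an NCR, and let $\pp$ be a minimal prime. Since $R$ is reduced, $R_\pp=K$ is a field, and $M_\pp\neq0$ since $M$ has full support. So $\End_R(M)_\pp$ is a matrix algebra over $K$, and $\delta=1$. By Theorem \ref{Thm:general}, $R$ is birationally acyclic. If $R$ is excellent, then $\widetilde R$ is a finite product of birationally acyclic normal domains. Now (1) and (2) follow from Prop.~\ref{Prop:compare}, where for (2) one first replaces $Y$ by the disjoint union of its components. Finally, (3) follows from (1).
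\end{proof}

\begin{Bem}
Taking $A=R$, we see that regular local rings are birationally acyclic. So Theorem \ref{Thm:main}(1) contains the theorem of \cite{CR15} that $R^if_*\OO_Y=0$ for $i>0$ when $f\colon Y\to X$ is a projective birational morphism of excellent regular schemes.
\end{Bem}

\subsection{Applications: centres, NCCRs and surfaces}

\begin{Cor}\label{Cor:centre}
Let $R$ be an excellent $\Q$-algebra, not necessarily reduced. Suppose that there is a module-finite $R$-algebra $A$ of finite global dimension with $\supp A=\Spec R$. Then $\widetilde R$ has rational singularities. This applies in particular if $A$ is an NCR of $R$, or if $R$ is the centre of $A$.
\end{Cor}

\begin{proof}
For each minimal prime $\pp$ there is a simple $A_\pp$-module, and $\delta$ is invertible in $R$. So $R$ is birationally acyclic by Theorem \ref{Thm:general}, and Prop.~\ref{Prop:compare}(2) applies.
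\end{proof}

This removes homological homogeneity from the theorem of \cite{SV}. The characteristic two example in \cite[\S5]{SV} shows that the corollary fails for general algebras in positive characteristic. For NCCRs, however, the characteristic plays no role.

\begin{Cor}\label{Cor:nccr}
Let $R$ be a reduced excellent ring with an NCCR. Then $\widetilde R$ is Cohen--Macaulay, and all its local rings are pseudo-rational.
\end{Cor}

\begin{proof}
NCCRs localize, so let $R$ be local, with NCCR $A=\End_R(M)$. The centre of $A$ is $\widetilde R$ by \cite[Props.~2.14 and 2.15]{DFI}. Hence $M$ is an $\widetilde R$-module and $A=\End_{\widetilde R}(M)$. Let $B$ be one of the normal domains of which $\widetilde R$ is the product, and replace $M$ and $A$ by their $B$-components.

The right $A$-module $\Hom_B(M,B)$ has a finite projective resolution, with terms $\Hom_B(M,M_j)$ for some $M_j\in\add M$. Comparing ranks gives $\sum_j(-1)^j\rk M_j=1$. The generic trace of an endomorphism of $M_j$ is integral over $B$, so it lies in $B$. Thus the natural map
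\[
B\longrightarrow\bigoplus_j\End_B(M_j)
\]
is split by the alternating sum of the traces. Each $\End_B(M_j)$ is a $B$-module summand of a finite sum of copies of $A$. So $B$ is maximal Cohen--Macaulay over $R$, and is therefore a Cohen--Macaulay ring. Each local ring of $B$ has an NCR, so it is pseudo-rational by Theorem \ref{Thm:main} and Prop.~\ref{Prop:compare}.
\end{proof}

The proof of \cite[Thm.~3.5]{DFI} goes through \cite[Cor.~3.3]{DITV}, which concerns excellent Henselian rings with algebraically closed residue field. Excellence alone suffices.

\begin{Cor}\label{Cor:surface}
A reduced excellent ring $R$ of dimension at most two has an NCR if and only if $\widetilde R$ has rational singularities.
\end{Cor}

\begin{proof}
One direction is Theorem \ref{Thm:main}(1). For the other we use Van den Bergh's tilting bundle. Let $B$ be a factor of $\widetilde R$, and let $f\colon Y\to\Spec B$ be a projective resolution. Its fibres have dimension at most one, and $\RG(Y,\OO_Y)=B$.

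By \cite[\S3.2]{VdBflops} there is a globally generated vector bundle $\mc P$ on $Y$ such that $\mathbf R\Hom(\mc P,-)$ is an equivalence from $\mathbf D^b(\operatorname{coh}Y)$ to $\mathbf D^b(\operatorname{mod}\End\mc P)$. Under this equivalence, modules correspond to complexes with cohomology in degrees $-1$ and $0$. Since $Y$ is regular of dimension at most two, the groups $\Ext^j$ between such complexes vanish for $j>5$. So $\End\mc P$ has finite global dimension.

Put $M_B=\Gamma(Y,\mc P)$. Then $\mc P$ is $f^*M_B$ modulo torsion, so $\End\mc P=\End_B(M_B)$. The modules $M_B$ are torsion-free over their respective factors, whence $\End_R(\bigoplus_BM_B)=\prod_B\End_B(M_B)$. This is an NCR of $R$.
\end{proof}

\section{Some examples}\label{Sec:examples}

Two strengthenings of Theorem \ref{Thm:main} suggest themselves: that $\widetilde R$ is always Cohen--Macaulay, and that the converse holds, as it does for surfaces. We show that both are false.

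\subsection{NCRs of rings that are not Cohen--Macaulay}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $q\geq4$ be a power of $p$. Let the cyclic group $G$ of order $q$ permute the variables of $S=k[x_1,\dots,x_q]$ cyclically. Let $R$ be the localization of $S^G$ at its homogeneous maximal ideal $\mm$. This is a normal domain of dimension $q$, and it has depth $3$ by \cite{ES}.

\begin{Thm}\label{Thm:nonCM}
The ring $R$ has an NCR of global dimension at most $q+2$, given by a reflexive module. Thus in every positive characteristic there is a normal local domain with an NCR that is not Cohen--Macaulay. In characteristic two there is one of dimension three.
\end{Thm}

\begin{proof}
Let $V$ be the direct sum of the $q$ indecomposable modules over $kG\cong k[t]/(t^q)$. Put
\[
M=(S\otimes V)^G,\qquad A=\End_{S\rtimes G}(S\otimes V)=(S\otimes\End_kV)^G .
\]
Both are reflexive over $S^G$. As $q\geq4$, the group acts freely outside a closed subset of codimension at least two. So $A\to\End_{S^G}(M)$ is an isomorphism in codimension one, and hence an isomorphism. The ring $A$ is graded, and $A_0=\End_G(V)$ is the Auslander algebra of $kG$, which has global dimension two.

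We resolve $k$ over $S$ using the order complex of the Boolean lattice. Let $F_j$ have as $k$-basis the symbols
\[
(x^\alpha;I_1,\dots,I_j),\qquad\emptyset\neq I_1\subsetneq\dots\subsetneq I_j\subseteq\supp\alpha ,
\]
so that $F_0=S$ and $F_j=0$ for $j>q$. The ring $S$ acts on the monomial, and $G$ acts on all entries. Then $F_j\cong S\otimes V_j$, where $V_j$ is the $kG$-module spanned by the symbols with $x^\alpha=\prod_{s\in I_j}x_s$. The differential is the alternating sum of the maps that omit one $I_s$.

For $\alpha\neq0$ define
\[
\sigma(x^\alpha;I_1,\dots,I_j)=(-1)^j(x^\alpha;I_1,\dots,I_j,\supp\alpha),
\]
read as zero if $I_j=\supp\alpha$. This map is $G$-equivariant, and $d\sigma+\sigma d=1$ in every multidegree $\alpha\neq0$. So $F_\bullet\to k$ is a homotopy equivalence of complexes of $kG$-modules. It follows that
\[
\Hom_{S\rtimes G}(S\otimes V,F_\bullet\otimes V)=\Hom_G(V,F_\bullet\otimes V)\longrightarrow\Hom_G(V,V)=A_0
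\]
is a resolution of the right $A$-module $A_0$. Its terms are projective, because $V_j\otimes V\in\add V$. So $A_0$ has projective dimension at most $q$ over $A$, and every $A_0$-module has projective dimension at most $q+2$ over $A$.

The ideal $A_{>0}$ is nilpotent modulo $\mm A$, so the simple $A_\mm$-modules are $A_0$-modules. The global dimension of a module-finite algebra over a local ring is attained on a simple module (see \cite[\S5.3]{DFI}). Hence $\gl A_\mm\leq q+2$.

Finally take $q=4$. Translations along the line of $G$-fixed points commute with $G$. So the non-Cohen--Macaulay locus of $S^G$, which is closed and contains the origin, contains the image of this line. Localizing $R$ at the generic point of this image gives the three-dimensional example.
\end{proof}

By Theorem \ref{Thm:main} these invariant rings are birationally acyclic, and by Cor.~\ref{Cor:nccr} they have no NCCR. Dimension three is the least possible, as normal surfaces are Cohen--Macaulay.

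\subsection{Rational singularities without NCRs}
The obstruction comes from torsion in the Grothendieck group $K_0$ of vector bundles on a modification.

\begin{Prop}\label{Prop:torsion}
Let $R$ be a normal local domain with an NCR, and let $f\colon Y\to\Spec R$ be a modification. Let $U\subseteq\Spec R$ be a nonempty regular open set over which $f$ is an isomorphism. If $\mc N$ is a line bundle on $Y$ such that $[\mc N]-1$ is torsion in $K_0(Y)$, then $\mc N|_U$ is trivial.
\end{Prop}

\begin{proof}
Let $A=\End_R(M)$ be the NCR, and let $M^*=\Hom_R(M,R)$, a right $A$-module. Since $A$ has finite global dimension and $U$ is regular, there are homomorphisms
\[
K_0(Y)\longrightarrow K_0(A)\longrightarrow K_0(U)
\]
given by $[\mc E]\mapsto[\RG(Y,\mc E\otimes f^*M^*)]$ and $[P]\mapsto[(P\otimes_AM)|_U]$. Their composite sends $[\mc E]$ to $[\mc E|_U]\cdot\kappa$, where $\kappa=[(M^*\otimes_A^{\mathbf L}M)|_U]$ has rank one.

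A finitely generated projective $A$-module is determined by its reduction modulo $\rad A$, and $A/\rad A$ is semisimple. So $K_0(A)$ embeds in $K_0(A/\rad A)$ and is torsion-free. Therefore $[\mc N|_U]\cdot\kappa=\kappa$. Taking determinants shows that $\mc N|_U$ is trivial.
\end{proof}

\begin{ex}\label{Ex:Enriques}
Let $d\geq3$, let $X$ be a complex Enriques surface, and let $H$ be an ample line bundle on $Z=X\times\PP^{d-3}$. Let $R$ be the completion of the section ring $\bigoplus_{m\geq0}H^0(Z,H^m)$ at its vertex. It is an isolated normal singularity of dimension $d$, and the total space of $H^{-1}$ gives a resolution $Y$ by base change.

We have $H^i(Z,H^m)=0$ for $i>0$ and $m\geq0$. For $m=0$ this follows from $p_g(X)=q(X)=0$. For $m>0$ it follows from Kodaira vanishing, since $\omega_Z^{-1}$ is nef. So $R$ has a rational singularity.

The class $x=[\omega_X]-1\in K_0(X)$ satisfies $(1+x)^2=1$ and $x^3=0$, whence $4x=0$. Let $\mc N$ be the pullback of $\omega_X$ to $Y$. Then $[\mc N]-1$ is torsion. The class group of the section ring is $\Pic(Z)/\Z H$, and it injects into the class group of $R$, see \cite[\S\S6 and 10]{Fossum}. The pullback of $\omega_X$ to $Z$ is nontrivial and numerically trivial, so it is not a power of $H$. Thus $\mc N$ is nontrivial on the punctured spectrum of $R$. By Prop.~\ref{Prop:torsion}, $R$ has no NCR.
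\end{ex}

So two is the largest dimension in which rationality characterizes the existence of an NCR. We do not know a characterization in higher dimension, and the first case would be:

\begin{Qu}
Which three-dimensional complete rational singularities over $\mathbb C$ have an NCR?
\end{Qu}

\end{document}
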